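\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}

\title{Asymmetric Burgers vortices are not unique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Burgers vortex is a steady viscous vortex column in a linear straining flow. One is known to exist for every circulation $\Gamma$ and every asymmetry $\lambda\in[0,1)$ of the strain. We answer the question of its uniqueness in the negative: there are at least three when $\log\frac{\e}{1-\lambda}\ll\Gamma\ll(1-\lambda)^{-1/2}$. The exponent $1/2$ is sharp, since the vortex is unique among all bounded integrable vorticities once $\Gamma$ exceeds $(1-\lambda)^{-1/2}$ by a power of the logarithm. Both results rest on the fact that every Burgers vortex is less concentrated than the Gaussian one.
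\end{abstract}

\section{Introduction}

This paper is about steady solutions of the three-dimensional Navier--Stokes equation, with unit viscosity, of the form
\[
\Big(-\tfrac{1+\lambda}{2}x_1,\ -\tfrac{1-\lambda}{2}x_2,\ x_3\Big)+\Gamma\big(u_1(x_1,x_2),\ u_2(x_1,x_2),\ 0\big).
\]
The first term is a strain with asymmetry $\lambda\in[0,1)$ and the second is a vortex column with circulation Reynolds number $\Gamma$. After a reflection, $\Gamma\geq0$. The normalized vorticity $\omega=\partial_1u_2-\partial_2u_1$ solves
\begin{equation}\label{eq:burgers}
\Delta\omega+\dv(Mx\,\omega)=\Gamma u\cdot\nabla\omega,\qquad u=K*\omega,\qquad\int_{\R^2}\omega=1,
\end{equation}
where
\[
M:=\tfrac12\operatorname{diag}(1+\lambda,1-\lambda),\qquad K(x):=\frac{x^\perp}{2\pi|x|^2},\qquad x^\perp:=(-x_2,x_1).
\]
For $\lambda=0$, the only solution is the one found by Burgers~\cite{Bu48},
\[
G(x):=\tfrac1{4\pi}\e^{-|x|^2/4}.
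\]
For $\lambda\in(0,1)$ there is no formula, but a solution exists for every $\Gamma$~\cite{Ma09b}. To our knowledge, it has remained open whether $\lambda$ and $\Gamma$ determine it; see the survey~\cite{GM18} and Subsection~\ref{ss:related}. We show that they do not, and we find, up to a logarithmic factor, the Reynolds number beyond which they do.

\subsection{Statement of main results}

Throughout, $\delta:=1-\lambda\in(0,1]$.

\begin{definition}
A \emph{Burgers vortex} with parameters $(\lambda,\Gamma)$ is a distributional solution $\omega\in L^1(\R^2)\cap L^\infty(\R^2)$ of~\eqref{eq:burgers}. No sign, symmetry, or rate of decay is assumed.
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm:three}
There are absolute constants $C,c>0$ such that, whenever
\[
C\log(\e/\delta)\leq\Gamma\leq c\,\delta^{-1/2},
\]
there are at least three Burgers vortices with parameters $(\lambda,\Gamma)$. Two of them satisfy
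\[
\|\omega_{\mathrm{tube}}-G\|_{L^1}\leq C\,\frac{\log\Gamma}{\Gamma}\quad\text{and}\quad\|\omega_{\mathrm{layer}}\|_{L^2}^2\leq C\sqrt\delta.
\]
\end{theorem}

The second result shows that the upper end of this range is nearly optimal.

\begin{theorem}\label{thm:one}
There are absolute constants $C,A>0$ such that, whenever
\[
\Gamma\geq C\,\delta^{-1/2}\big(\log(\e/\delta)\big)^A,
\]
there is exactly one Burgers vortex with parameters $(\lambda,\Gamma)$. It satisfies $\|\omega-G\|_{L^1}\leq C\Gamma^{-1}\log\Gamma$.
\end{theorem}

Together they immediately give the following.

\begin{corollary}
Let $\Gamma_*(\lambda)$ be the infimum of those $\Gamma_1\geq0$ such that the Burgers vortex is unique for all $\Gamma>\Gamma_1$. Then $\Gamma_*(\lambda)<\infty$ for every $\lambda\in[0,1)$, and
\[
\Gamma_*(\lambda)=(1-\lambda)^{-\frac12+o(1)}\quad\text{as }\lambda\to1.
\]
\end{corollary}

\begin{remark}
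The two theorems leave undecided the range $\Gamma<C\log(\e/\delta)$ and the logarithmic window above $c\delta^{-1/2}$. We make no claim about the exact number of solutions in Theorem~\ref{thm:three}, or about their dynamical stability.
\end{remark}

The estimate behind both theorems is stated in terms of the concentration order, as used by Hess-Childs, Raqu\'epas, and Rowan~\cite{HRR25}.

\begin{definition}
For a probability density $f$ on $\R^2$ and $\alpha\geq0$, let $C_f(\alpha):=\sup_{|E|=\alpha}\int_Ef$. We write $f\preceq g$ if $C_f\leq C_g$.
\end{definition}

\begin{theorem}\label{thm:concentration}
Every Burgers vortex is positive and satisfies $\omega\preceq G$. In particular, $\omega\leq\frac1{4\pi}$. Moreover, if $\Gamma>0$, then for all $\alpha\geq0$,
\begin{equation}\label{eq:concentration}
0\leq C_G(\alpha)-C_\omega(\alpha)\leq1-8\pi\|\omega\|_{L^2}^2=-\frac{4\pi\lambda}{\Gamma}\int x_1x_2\,\omega\leq\frac{8\pi}{\Gamma\sqrt\delta}.
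\end{equation}
\end{theorem}

\section{Discussion and background}

\subsection{Motivation and interpretation of results}

Burgers vortices are the standard model for the intense vortex filaments seen in turbulent flows. The strain around such a filament has no reason to be axisymmetric, which is what led to the study of $\lambda>0$ in~\cite{RS84,MKO94}.

To see why concentration is relevant, write~\eqref{eq:burgers} as
\begin{equation}\label{eq:v}
\Delta\omega+\tfrac12\dv(x\omega)=v\cdot\nabla\omega,\qquad v:=\Gamma u+\tfrac\lambda2(-x_1,x_2).
\end{equation}
The nonlinearity and the asymmetry now both sit in the divergence-free field $v$. The function $t^{-1}\omega(x/\sqrt t)$ solves the advection-diffusion equation with drift $t^{-1/2}v(x/\sqrt t)$, starting from a Dirac mass. The main theorem of~\cite{HRR25} says that for a bounded divergence-free drift, such a solution is less concentrated than the heat kernel. Our drift is unbounded, but the conclusion $\omega\preceq G$ survives. It is essential that this comparison loses no constant: we subtract $C_\omega$ from $C_G$ and show that the difference is small.

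The following heuristic explains Theorem~\ref{thm:three}; it plays no part in the proofs. For small $\delta$, the strain confines vorticity to a region of width $1$ and length $\delta^{-1/2}$. Vorticity spread over this region forms a \emph{layer} with velocity jump $\Gamma\sqrt\delta$, which is too weak to roll up if $\Gamma\sqrt\delta\ll1$. Vorticity gathered into a round \emph{tube} spins so fast that it only feels the angular average of the strain, out to radius $\sqrt\Gamma$. It leaks at a rate $\e^{-c\Gamma}$ and what leaks returns in a time of about $\delta^{-1}$. So the tube also persists if $\Gamma\gg\log(1/\delta)$.

\subsection{Rearrangements and the logarithmic Sobolev inequality}

For a probability density $f$, let $f^\sharp:(0,\infty)\to[0,\infty)$ be its decreasing rearrangement, so that $C_f(\alpha)=\int_0^\alpha f^\sharp$. For the Gaussian,
\[
G^\sharp(\alpha)=\tfrac1{4\pi}\e^{-\alpha/4\pi},\qquad C_G(\alpha)=1-\e^{-\alpha/4\pi}.
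\]
Besides textbook facts on elliptic equations and the Leray--Schauder degree~\cite{De85}, we use one outside result.

\begin{theorem}[Dolbeault, Esteban, Figalli, Frank, and Loss~\cite{DEFFL}]\label{thm:lsi}
There is $c>0$ such that every probability density $f$ on $\R^2$ with finite variance and $\sqrt f\in H^1$ satisfies
\[
\int\frac{|\nabla f|^2}{f}-\int f\log f-2-\log4\pi\geq c\inf_{a\in\R^2}\big\|\sqrt f-\sqrt{G(\,\cdot-a)}\big\|_{L^2}^2.
\]
\end{theorem}

This is their stability estimate for the Gaussian logarithmic Sobolev inequality, applied after a dilation to $\sqrt{f/G}$. Their infimum also runs over scalar multiples of $\sqrt{G(\,\cdot-a)}$, which changes it by at most a factor of $2$.

\subsection{Related literature on Burgers vortices and rearrangements}\label{ss:related}

Asymmetric Burgers vortices were computed numerically by Robinson and Saffman~\cite{RS84} and by Prochazka and Pullin~\cite{PP98}. Moffatt, Kida, and Ohkitani~\cite{MKO94} derived formal asymptotics for large $\Gamma$ and argued that fast rotation lets a vortex survive a strongly asymmetric strain. The collapse of a sufficiently strong stretched layer into tubes was described by Lin and Corcos~\cite{LC84} and by Neu~\cite{Ne84}. The heuristic above combines these two mechanisms.

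The rigorous theory is due to Gallay and Wayne and to Maekawa. Uniqueness for $\lambda=0$ is contained in~\cite{GW05}. Solutions were constructed for small $\Gamma$ in~\cite{GW06}, for small $\lambda$ in~\cite{GW07}, for $\lambda<\frac12$ and large $\Gamma$ in~\cite{Ma09a}, and for all parameters in~\cite{Ma09b}. The last paper is the closest to ours. It also gives a nearly Gaussian solution as $\Gamma\to\infty$ with $\lambda<1$ fixed, with finer asymptotics than we state. For $\lambda>0$, the uniqueness statements we know of are perturbative: they require small $\Gamma$, or hold near an approximate solution. Theorem~\ref{thm:one} has no such restriction, and the tube of Theorem~\ref{thm:three} exists for $1-\lambda$ exponentially small in $\Gamma$.

Gallagher, Gallay, and Lions~\cite{GGL05} combined a concentration comparison with the second moment identity to characterize the Lamb--Oseen vortex, which covers $\lambda=0$. For $\lambda>0$ the variance of $\omega$ is no longer known, and~\eqref{eq:concentration} takes its place. We prove the comparison with the level set method of Talenti~\cite{Ta76}, which was applied to incompressible drifts in~\cite{INRZ10}. The description of the linearized Euler operator in Section~\ref{sec:one} follows~\cite{GW07,Ma11,GS24}.

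\subsection{Overview of the argument}

Two exact identities, for the energy and for the moment $\int x_1x_2\,\omega$, compute $\|\omega\|_{L^2}$ in terms of that moment divided by $\Gamma$. Since $\omega\preceq G$, near equality of the $L^2$ norms forces near equality of the concentrations, and hence of the entropies. Theorem~\ref{thm:lsi} then puts $\omega$ close to a translate of $G$. No linearization is involved, so this applies to every solution. It is the content of Section~\ref{sec:concentration}.

In Section~\ref{sec:three} we define layers and tubes by inequalities, and show that a solution which satisfies them does so strictly. Layers can therefore be continued from $\Gamma=0$, and tubes from $\lambda=0$. Each class has degree one, as does the set of all solutions, so there must be a third solution. In Section~\ref{sec:one} we show that every solution is a tube when $\Gamma\sqrt\delta$ is large, and that there is only one tube.

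\paragraph{Notation.}
We use polar coordinates $(r,\theta)$ and write $\|\cdot\|_p$ for $L^p$ norms, $G_a:=G(\,\cdot-a)$, and $\psi_f:=\frac1{2\pi}\log|\cdot|*f$, so that $K*f=\nabla^\perp\psi_f$. We set
\[
Q(x):=2Mx\cdot x=(1+\lambda)x_1^2+\delta x_2^2,\quad\text{so that}\quad Q(x)\geq\delta|x|^2\ \text{ and }\ Q(x)\geq2\sqrt\delta\,|x_1x_2|.
\]
The constant in $X\lesssim Y$ is absolute unless a subscript says otherwise, and ``$\Gamma$ large'' means larger than an absolute constant. For large $\Gamma$ we put $\ell:=\log\Gamma$ and write $X\lessapprox Y$ if $X\leq\ell^CY$ with $C$ absolute.

\section{Proof of Theorem~\ref{thm:concentration}}\label{sec:concentration}

Let $G_\lambda$ be the probability density proportional to $\e^{-Q/4}$, and let $H_\lambda$ be the Hilbert space of $f$ such that $f/G_\lambda\in H^1(G_\lambda\dd x)$. It embeds compactly in $L^2(G_\lambda^{-1}\dd x)$ and in $L^1\cap L^4$. Set
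\[
L_0f:=\Delta f+\dv(Mx\,f)=\dv\big(G_\lambda\nabla(f/G_\lambda)\big).
\]
By the Gaussian Poincar\'e inequality, $L_0^{-1}\dv$ is a bounded map from vector fields in $L^2(G_\lambda^{-1}\dd x)$ to functions in $H_\lambda$ with integral zero. The velocity $u$ of a Burgers vortex is bounded, and we write
\[
Lf:=L_0f-\Gamma\dv(uf),\qquad L^*\varphi:=\Delta\varphi+(\Gamma u-Mx)\cdot\nabla\varphi.
\]
Fix a smooth radial function $\chi$ with $0\leq\chi\leq1$, equal to $1$ on $B_1$ and supported in $B_2$, and let $\chi_R:=\chi(\,\cdot/R)$.

\begin{lemma}\label{lem:regular}
Every Burgers vortex is a positive Schwartz function and belongs to $H_\lambda$.
\end{lemma}

\begin{proof}
Suppose $f\in L^1\cap L^2$ and $Lf=0$. By elliptic regularity and Kato's inequality, $L|f|\geq0$. The functions $L^*\chi_R$, $R\geq1$, are uniformly bounded and vanish on $B_R$, so testing with $\chi_R$ shows that $L|f|=0$. Thus $f_+$ and $f_-$ are solutions, and by Harnack's inequality $f$ has a strict sign or vanishes identically. It follows that $\omega>0$, and that $\omega$ is the only such $f$ with integral $1$.

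The operator $f\mapsto\Gamma L_0^{-1}\dv(uf)$ is compact on $H_\lambda$. A fixed point of it solves $Lf=0$ and has integral zero, so it vanishes. By the Fredholm alternative, $f=G_\lambda+\Gamma L_0^{-1}\dv(uf)$ has a solution in $H_\lambda$, and this solution is $\omega$. Interior elliptic estimates turn the Gaussian decay in $L^2$ into rapid decay of all derivatives.
\end{proof}

In particular, $\int\omega L^*\varphi=0$ for smooth $\varphi$ whose derivatives grow polynomially. We call this \emph{testing with $\varphi$}. For the nonlinear term we use the classical symmetrization
\begin{equation}\label{eq:sym}
\int f\,(K*f)\cdot\nabla\varphi=\frac12\iint K(x-x')\cdot\big(\nabla\varphi(x)-\nabla\varphi(x')\big)f(x)f(x')\dd x\dd x',
\end{equation}
in which the kernel is bounded by $\|\nabla^2\varphi\|_\infty$. The next lemma is where the divergence-free drift drops out.

\begin{lemma}\label{lem:levels}
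Every Burgers vortex satisfies $\int|\nabla\omega|^2/\omega=1$. If $h_0\geq0$, $U$ is a connected component of $\{\omega>h_0\}$, and $\mu(h):=|U\cap\{\omega>h\}|$, then
\[
\mu(h_1)-\mu(h_2)\geq4\pi\log(h_2/h_1)\quad\text{for }h_0<h_1<h_2<\sup_U\omega.
\]
\end{lemma}

\begin{proof}
Let $h\in(h_0,\sup_U\omega)$ be a regular value and let $\Sigma$ be the boundary of $U\cap\{\omega>h\}$. Integrate~\eqref{eq:burgers} over this set. As $\dv(Mx-\Gamma u)=1$, we obtain
\[
\int_\Sigma|\nabla\omega|=h\mu(h).
\]
For $U=\R^2$, the coarea formula then gives $\int|\nabla\omega|^2/\omega=\int_0^\infty\mu=1$. In general, the isoperimetric and Cauchy--Schwarz inequalities give
\[
4\pi\mu(h)\leq\int_\Sigma|\nabla\omega|\int_\Sigma|\nabla\omega|^{-1}=-h\mu(h)\mu'(h).
\]
By Sard's theorem, $-\mu'(h)\geq4\pi/h$ almost everywhere. Since $\mu$ is decreasing, this can be integrated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:concentration}]
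Lemma~\ref{lem:levels} with $U=\R^2$ says that $\omega^\sharp/G^\sharp$ is nondecreasing. Hence $k:=C_G-C_\omega$ is a concave function of the variable $t=C_G(\alpha)\in(0,1)$. It tends to zero at both ends, so $k\geq0$. Integrating by parts and using that $\omega^\sharp$ decreases and $G^\sharp=(1-t)/4\pi$,
\[
1-8\pi\|\omega\|_2^2=8\pi\int_0^\infty(G^\sharp+\omega^\sharp)k'\dd\alpha\geq8\pi\int_0^\infty(-G^\sharp)'k\dd\alpha=2\int_0^1k\dd t\geq\sup k.
\]
The last step is concavity again.

Let $q:=\iint\frac{(x_1-x_1')^2-(x_2-x_2')^2}{|x-x'|^2}\,\omega(x)\omega(x')\dd x\dd x'$. Testing with $x$, $|x|^2$, and $x_1x_2$ and using~\eqref{eq:sym},
\begin{equation}\label{eq:moments}
\int x\,\omega=0,\qquad\int Q\,\omega=4,\qquad\int x_1x_2\,\omega=\frac{\Gamma q}{4\pi}.
\end{equation}
Now test with $\psi_\omega$. Since $u\cdot\nabla\psi_\omega=0$, the same symmetrization gives
\[
\|\omega\|_2^2=\int\omega\,Mx\cdot\nabla\psi_\omega=\frac{1+\lambda q}{8\pi}.
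\]
Eliminating $q$ proves the equality in~\eqref{eq:concentration}. The last inequality follows from $\int|x_1x_2|\,\omega\leq2/\sqrt\delta$.
\end{proof}

We will mostly use Theorem~\ref{thm:concentration} in the following form.

\begin{corollary}\label{cor:gaussian}
Let $\Gamma$ be large and let $\omega$ be a Burgers vortex with $\int|x|^2\omega\leq\Gamma^3$. There is $a\in\R^2$ such that $\eta:=\|\sqrt\omega-\sqrt{G_a}\|_2$ satisfies
\begin{equation}\label{eq:eta}
\eta^2\lesssim\frac\ell\Gamma\Big|\int x_1x_2\,\omega\Big|+\Gamma^{-2}.
\end{equation}
Moreover, for any $a$ and the corresponding $\eta$, the difference $h:=\omega-G_a$ satisfies
\begin{equation}\label{eq:h}
\|h\|_1+\|h\|_2\lesssim\eta,\qquad\|K*h\|_\infty\lesssim\ell\eta+\Gamma^{-1}.
\end{equation}
\end{corollary}

\begin{proof}
The probability density $p:=(1-\Gamma^{-2})G^\sharp+\Gamma^{-2}(1+\alpha)^{-2}$ on $(0,\infty)$ satisfies
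\[
-\log p\leq2\Gamma^{-2}+\log4\pi+w,\qquad w(\alpha):=\min\Big(\frac\alpha{4\pi},\ 2\ell+2\log(1+\alpha)\Big).
\]
Since $\int wG^\sharp\leq1$, Jensen's inequality and an integration by parts give, with $k=C_G-C_\omega$,
\[
-\int\omega\log\omega\leq-\int_0^\infty\omega^\sharp\log p\leq2\Gamma^{-2}+\log4\pi+1+\int_0^\infty w'k.
\]
By Chebyshev's inequality, $k(\alpha)\leq1-C_\omega(\alpha)\leq\pi\Gamma^3/\alpha$. Splitting at $\alpha=\Gamma^5$, the last integral is $\lesssim\ell\sup k+\Gamma^{-2}$. Now~\eqref{eq:eta} follows from Theorem~\ref{thm:lsi}, Lemma~\ref{lem:levels}, and~\eqref{eq:concentration}.

The first bound in~\eqref{eq:h} holds because $\sqrt\omega+\sqrt{G_a}$ is bounded in $L^2\cap L^\infty$. For the second, split $K$ at the radii $\Gamma^{-1}$ and $1$ to get $\|K*h\|_\infty\lesssim\Gamma^{-1}\|h\|_\infty+\sqrt\ell\,\|h\|_2+\|h\|_1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:three}}\label{sec:three}

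\subsection{Reduction to two a priori estimates}

Let $\gamma(x_1)$ be the probability density on $\R$ proportional to $\e^{-(1+\lambda)x_1^2/4}$, and define
\[
\|f\|_*^2:=\int_{\R^2}\frac{|f(x)|^2}{\gamma(x_1)}\dd x,\qquad N(f):=\|f\|_*^{1/2}\|\partial_2f\|_*^{1/2}.
\]
The functional $N$ is continuous on $H_\lambda$. The first estimate, proved in Subsection~\ref{ss:layer}, isolates the layers.

\begin{proposition}\label{prop:layer}
There is $\varepsilon_0>0$ such that, if $\delta\leq\varepsilon_0$ and $\omega$ is a Burgers vortex with $\Gamma N(\omega)\leq\varepsilon_0$, then $N(\omega)\leq2\sqrt\delta$ and $\|\omega\|_2^2\lesssim\sqrt\delta$.
\end{proposition}

To define tubes, fix $A_0$ such that $|K*G_a-K|\leq A_0r^{-2}$ whenever $|a|\leq1\leq r$, and set
\[
\rho:=10^{-4}\sqrt\Gamma.
\]

\begin{definition}
A Burgers vortex is a \emph{tube} if
\begin{gather}
\sup_{r\geq1}\big(|u-K|-A_0r^{-2}\big)\leq\Gamma^{-1/2},\label{eq:T1}\\
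\int_{r>\rho}\omega\leq\delta^3\Gamma^{-2}.\label{eq:T2}
\end{gather}
\end{definition}

We study tubes in the range
\begin{equation}\label{eq:range}
\Gamma\text{ large},\qquad\delta\geq\exp(-10^{-5}\rho^2).
\end{equation}
The second estimate is proved in Subsection~\ref{ss:tube}.

\begin{proposition}\label{prop:tube}
Assume~\eqref{eq:range}. Every tube satisfies~\eqref{eq:T1} and~\eqref{eq:T2} with strict inequality, and
\begin{equation}\label{eq:tube}
\|\omega-G\|_1+\|\omega-G\|_2\lesssim\frac\ell\Gamma,\qquad\|K*(\omega-G)\|_\infty\lesssim\frac{\ell^2}\Gamma.
\end{equation}
\end{proposition}

By Lemma~\ref{lem:regular} and elliptic regularity, the Burgers vortices are exactly the fixed points in $H_\lambda$ of
\[
T_{\lambda,\Gamma}(f):=G_\lambda+\Gamma L_0^{-1}\dv\big((K*f)f\big).
\]
We identify all the spaces $H_\lambda$ with $H^1$ of the standard Gaussian measure, through $f\mapsto(f/G_\lambda)(M^{-1/2}\,\cdot\,)$. Convolution with $K$ maps $L^1\cap L^4$ to $L^\infty$. So $T$ is continuous and compact as a function of $(\lambda,\Gamma,f)$, for $(\lambda,\Gamma)$ in any compact subset of $[0,1)\times[0,\infty)$. If a set of Burgers vortices is open and closed in the set of all of them, its \emph{degree} is the Leray--Schauder degree of $I-T_{\lambda,\Gamma}$ on a small neighborhood of it.

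\begin{lemma}\label{lem:degree}
The Burgers vortices are bounded in $H_\lambda$, locally uniformly in $(\lambda,\Gamma)$, and the set of all of them has degree $1$. In particular, it is not empty.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:concentration}, $\|u\|_\infty\lesssim\|\omega\|_1^{1/2}\|\omega\|_\infty^{1/2}\lesssim1$. Multiplying~\eqref{eq:burgers} by $f:=\omega/G_\lambda$ gives $\|\nabla f\|\lesssim\Gamma\|f\|$ in $L^2(G_\lambda\dd x)$. Since $\int|f|G_\lambda=1$, the compact embedding gives $\|f\|\leq\varepsilon\|\nabla f\|+C_\varepsilon$ for every $\varepsilon>0$, locally uniformly in $\lambda$. This proves the bound. The degree is computed by deforming $\Gamma$ to $0$, where $T$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
If $C$ is large and $c$ is small, the hypothesis implies~\eqref{eq:range}, as well as $\delta\leq\varepsilon_0$ and $3\Gamma\sqrt\delta\leq\varepsilon_0$.

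First keep $\lambda$ fixed and let the circulation run over $[0,\Gamma]$. By Proposition~\ref{prop:layer}, no solution along this path has $N=3\sqrt\delta$, and the solution $G_\lambda$ at circulation zero has $N<3\sqrt\delta$. By homotopy invariance, the set of Burgers vortices with parameters $(\lambda,\Gamma)$ and $N<3\sqrt\delta$ has degree $1$. We call its elements layers.

Next keep $\Gamma$ fixed and let the asymmetry run over $[0,\lambda]$. Condition~\eqref{eq:range} holds along this path. By Proposition~\ref{prop:tube}, the tubes form an open and closed subset of all solutions along the path, so their degree is constant. At asymmetry zero, Lemma~\ref{lem:levels} and~\eqref{eq:moments} give
\[
\int\big|\nabla\log\omega+\tfrac x2\big|^2\omega=1-2+1=0,
\]
so the only solution is $G$, which is a tube. Hence the set of tubes has degree $1$.

Layers have $\|\omega\|_2^2\lesssim\sqrt\delta$, while tubes have $\|\omega\|_2^2=\frac1{8\pi}+O(\ell/\Gamma)$. For small $c$ the two sets are therefore disjoint. Both are nonempty and their degrees add up to $2$. By Lemma~\ref{lem:degree}, there is a Burgers vortex that belongs to neither.
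\end{proof}

\subsection{Proof of Proposition~\ref{prop:layer}}\label{ss:layer}

The main point is the last bound of the next lemma: to leading order, a layer does not transport vorticity along itself.

\begin{lemma}\label{lem:layer}
Let $\omega$ be a Burgers vortex, $N:=N(\omega)$, and $j(x_2):=\int u_2\omega\dd x_1$. Then
\[
\|u\|_\infty\lesssim N,\qquad\|\omega\,\partial_2u\|_*\lesssim N\|\partial_2\omega\|_*,\qquad\|j\|_{L^2(\R)}\lesssim N\|\partial_2\omega\|_*.
\]
\end{lemma}

\begin{proof}
After a Fourier transform in $x_2$, the Biot--Savart law reads
\[
\hat u(x_1,k)=\frac12\int\big(\mathrm i\operatorname{sgn}k,\ \operatorname{sgn}(x_1-x_1')\big)\,\e^{-|k||x_1-x_1'|}\,\hat\omega(x_1',k)\dd x_1'.
\]
Let $b(k)^2:=\int|\hat\omega(x_1,k)|^2\gamma^{-1}\dd x_1$, so that $\int(1+|x_1|)|\hat\omega|\dd x_1\lesssim b(k)$. Then $|\hat u|\lesssim b$, and therefore
\[
\|u\|_\infty\lesssim\|b\|_1\lesssim\|b\|_2^{1/2}\|kb\|_2^{1/2}\lesssim N,\qquad\sup_{x_1}\|\partial_2u(x_1,\cdot\,)\|_2\lesssim\|\partial_2\omega\|_*.
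\]
The function $m(x_1):=\sup_{x_2}\omega$ satisfies $m^2\leq\|\omega(x_1,\cdot\,)\|_2\|\partial_2\omega(x_1,\cdot\,)\|_2$, so $\int m^2/\gamma\leq N^2$. The second bound follows.

Let $u_2^0(x):=\frac12\int\operatorname{sgn}(x_1-x_1')\,\omega(x_1',x_2)\dd x_1'$. By antisymmetry, $\int u_2^0\omega\dd x_1=0$. Since $1-\e^{-t}\leq t$, we also have $\|(u_2-u_2^0)(x_1,\cdot\,)\|_2\lesssim(1+|x_1|)\|\partial_2\omega\|_*$. Thus
\[
\|j\|_2\lesssim\|\partial_2\omega\|_*\int(1+|x_1|)\,m\dd x_1\lesssim N\|\partial_2\omega\|_*.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:layer}]
For $i\in\{0,1\}$, the function $f=\partial_2^i\omega$ solves
\[
L_0f+\tfrac{i\delta}2f=\dv\Phi,\qquad\Phi:=\Gamma\partial_2^i(u\omega),
\]
and $\|\Phi\|_*\lesssim\Gamma N\|f\|_*$ by Lemma~\ref{lem:layer}. Multiply by $\chi_R^2f/\gamma$ and let $R\to\infty$ to get
\[
\int\gamma\,|\nabla(f/\gamma)|^2=\frac{(1+2i)\delta}4\|f\|_*^2+\int\Phi\cdot\nabla(f/\gamma).
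\]
With the Poincar\'e inequality for $\gamma$, this yields
\[
\Big\|f-\gamma\int f\dd x_1\Big\|_*\lesssim(\sqrt\delta+\Gamma N)\|f\|_*.
\]
So for small $\varepsilon_0$, the marginal $p:=\int\omega\dd x_1$ satisfies $\|\omega\|_*\leq2\|p\|_2$ and $\|\partial_2\omega\|_*\leq2\|p'\|_2$.

Integrating~\eqref{eq:burgers} over a half-plane gives $p'+\frac\delta2x_2p=\Gamma j$. We multiply by $p'$ and use Lemma~\ref{lem:layer}:
\[
\|p'\|_2^2\leq\tfrac\delta4\|p\|_2^2+C\Gamma N\|p'\|_2^2.
\]
Hence $\|p'\|_2\leq\sqrt\delta\,\|p\|_2$ for small $\varepsilon_0$. As $p$ is a probability density,
\[
\|p\|_2^2\leq\|p\|_\infty\leq\|p\|_2^{1/2}\|p'\|_2^{1/2}\leq\delta^{1/4}\|p\|_2.
\]
Thus $\|p\|_2\leq\delta^{1/4}$ and $\|p'\|_2\leq\delta^{3/4}$, which gives both claims.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:tube}}\label{ss:tube}

We bound the tails of a tube with two Lyapunov functions. For later use we treat subsolutions with a source. In the next two lemmas $f,s\geq0$ are continuous and rapidly decaying, and $-Lf\leq s$ in the sense of distributions. Then
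\begin{equation}\label{eq:sub}
-\int fL^*F\leq\int sF
\end{equation}
for every smooth $F\geq0$ with polynomially growing derivatives. We let $E:=\exp(\min(r^2,\rho^2))$.

\begin{lemma}\label{lem:inner}
Let $\Gamma$ be large, let $\omega$ be a Burgers vortex satisfying~\eqref{eq:T1}, and let $0<\beta\leq\frac1{40}$. Then
\[
\int_{r\leq3\rho}\e^{\beta r^2/2}f\lesssim_\beta\int f+\int E^{25\beta}s.
\]
\end{lemma}

\begin{proof}
Let $R_0$ be a large absolute constant. We claim that $\omega\leq\frac1{8\pi}$ for $r\geq R_0$. Suppose this fails at a point $x$. Lemma~\ref{lem:levels} gives $\int|\nabla\omega|\leq1$, so there is a regular value $h\in(\frac1{32\pi},\frac1{16\pi})$ whose level set has length at most $32\pi$. The component of $\{\omega>h\}$ containing $x$ then lies in $B_{51}(x)$. By Lemma~\ref{lem:levels} its area is at least $4\pi\log2$, so $\int_{B_{51}(x)}\omega\geq\frac18\log2$. But this integral is the circulation of $u-K$ around $\partial B_{51}(x)$, which is $O(\Gamma^{-1/2}+R_0^{-2})$ by~\eqref{eq:T1}. This proves the claim.

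The field $v$ of~\eqref{eq:v} equals $\frac\Gamma{4\pi}\nabla^\perp\phi$, where
\[
\phi:=4\pi\psi_\omega+\frac{2\pi\lambda}\Gamma x_1x_2+\text{const}.
\]
Choose the constant so that $\phi(R_0,0)=2\log R_0$. On the annulus $R_0\leq r\leq10\rho$, \eqref{eq:T1} gives
\[
\Big|\nabla\phi-\frac{2x}{r^2}\Big|\leq4\pi\Gamma^{-1/2}+\frac{4\pi A_0}{r^2}+\frac{2\pi r}\Gamma\leq\frac1{50r}.
\]
Integrating the middle expression along the inner circle and then along a ray, we get $|\phi-2\log r|\leq\frac1{10}$. So on the annulus, $W:=\e^\phi$ satisfies $0.9r^2\leq W\leq1.11r^2$ and $|\nabla W|^2\leq5W$. Since $v\cdot\nabla W=0$, the claim gives
\[
L^*W=\big(4\pi\omega+|\nabla\phi|^2-\tfrac12x\cdot\nabla\phi\big)W\leq-\tfrac14W.
\]

Let $\vartheta$ be a smooth function that increases from $0$ to $1$ on $[2R_0^2,3R_0^2]$, equals $1$ up to $16\rho^2$, decreases to $0$ on $[16\rho^2,25\rho^2]$, and vanishes elsewhere. Put $F:=\int_0^W\vartheta(t)\e^{\beta t}\dd t$ on the annulus. It is constant near each boundary circle, so it extends smoothly by constants, with $0\leq F\leq\beta^{-1}E^{25\beta}$. On the annulus,
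\[
L^*F\leq\big((5\beta-\tfrac14)\vartheta(W)+5\max(\vartheta'(W),0)\big)W\e^{\beta W}\leq C-\tfrac18\vartheta(W)W\e^{\beta W}.
\]
As $\vartheta(W)=1$ for $2R_0\leq r\leq3\rho$, the lemma follows from~\eqref{eq:sub}.
\end{proof}

\begin{lemma}\label{lem:outer}
Let $\Gamma$ be large and let $\omega$ be a tube. If $0<\beta\leq\frac1{40}$ and $\delta^{-2}\leq\e^{\beta\rho^2}$, then
\[
\int(1+r^2)E^{\beta/4}f\lesssim_\beta\int f+\int(1+r^2)E^{25\beta}s.
\]
\end{lemma}

\begin{proof}
Let $\omega_{\rm in}$ be the restriction of $\omega$ to $B_\rho$. Lemma~\ref{lem:inner}, applied to $\omega$ itself, gives $\int r^2\omega_{\rm in}\lesssim1$. By~\eqref{eq:moments} and~\eqref{eq:T2},
\[
\Big|\int x\,\omega_{\rm in}\Big|=\Big|\int_{r>\rho}x\,\omega\Big|\leq\frac{2\delta}\Gamma,\qquad\|K*(\omega-\omega_{\rm in})\|_\infty\lesssim\|\omega-\omega_{\rm in}\|_1^{1/2}\leq\frac\delta\Gamma.
\]
Since $K$ has no radial component, a Taylor expansion of $K*\omega_{\rm in}$ shows that $\Gamma|u\cdot x|/r\lesssim\delta+\Gamma r^{-3}$ for $r\geq2\rho$. Therefore, for an absolute constant $C_1$,
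\[
(\Gamma u-Mx)\cdot\frac xr\leq-\frac{\delta r}4+\frac{C_1\Gamma}{r^3}\quad\text{for }r\geq2\rho.
\]
Let $\xi(r)$ increase smoothly from $0$ to $1$ on $[2\rho,3\rho]$, with $|\xi'|\lesssim\rho^{-1}$ and $|\xi''|\lesssim\rho^{-2}$. Define a radial function $F$ by $F(0)=0$ and
\[
F'(r)=\xi(r)\Big(r+\frac{12}{\delta r}\Big)\exp\Big(\frac{C_1\Gamma}{2r^2}\Big).
\]
The exponential is bounded for $r\geq2\rho$, so $0\leq F\lesssim\delta^{-1}r^2\mathbf 1_{r\geq2\rho}$. A direct computation gives
\[
L^*F\leq-\xi\,\big(1+\tfrac14\delta r^2\big)+C\delta^{-1}\mathbf 1_{2\rho\leq r\leq3\rho}.
\]
By~\eqref{eq:sub},
\[
\int_{r>3\rho}r^2f\lesssim\delta^{-2}\int_{2\rho\leq r\leq3\rho}f+\delta^{-2}\int_{r\geq2\rho}r^2s.
\]
Multiply by $\e^{\beta\rho^2/4}$ and use $\delta^{-2}\leq\e^{\beta\rho^2}$. Lemma~\ref{lem:inner} bounds the first term on the right, as well as the remaining integral over $r\leq3\rho$.
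\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tube}]
Lemma~\ref{lem:outer} with $f=\omega$, $s=0$, and $\beta=\frac1{40}$ gives $\int E^{1/160}\omega\lesssim1$. Thus $\int_{r>\rho}\omega\lesssim\e^{-\rho^2/160}$, and~\eqref{eq:T2} is strict by~\eqref{eq:range}. Testing with $r^8$ gives $\delta\int r^8\omega\lesssim\int(r^6+\Gamma r^7)\,\omega$, so $\int r^8\omega\lesssim(\Gamma/\delta)^8$. By the Cauchy--Schwarz inequality, $\int_{r>\rho}r^4\omega\lesssim(\Gamma/\delta)^4\e^{-\rho^2/320}$, and hence
\begin{equation}\label{eq:tails}
\int(1+r^4)E^{1/400}\omega\lesssim1.
\end{equation}

Let $a$ and $\eta$ be given by Corollary~\ref{cor:gaussian}. By~\eqref{eq:eta} and~\eqref{eq:tails}, $\eta$ is small. Since $-a=\int(x-a)(\omega-G_a)$, the Cauchy--Schwarz inequality gives $|a|\lesssim\eta(1+|a|)$, so $|a|\lesssim\eta$. At the cost of a constant in~\eqref{eq:eta}, we may then take $a=0$. Using~\eqref{eq:tails} once more,
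\[
\Big|\int x_1x_2\,\omega\Big|=\Big|\int x_1x_2\,(\omega-G)\Big|\lesssim\eta.
\]
Now~\eqref{eq:eta} gives $\eta\lesssim\ell/\Gamma$, and~\eqref{eq:h} gives~\eqref{eq:tube}. In particular, \eqref{eq:T1} is strict.
\end{proof}

\section{Proof of Theorem~\ref{thm:one}}\label{sec:one}

The theorem is a consequence of the next two statements.

\begin{proposition}\label{prop:all-tubes}
There is $A>0$ such that, if $\Gamma$ is large and $\Gamma\sqrt\delta\geq\ell^A$, then every Burgers vortex is a tube.
\end{proposition}

\begin{proposition}\label{prop:one-tube}
Under~\eqref{eq:range}, there is at most one tube.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
For large $C$, the hypothesis implies that $\Gamma$ is large and $\Gamma\sqrt\delta\geq\ell^A$. Then $\delta\geq\Gamma^{-2}$, so~\eqref{eq:range} holds. Existence follows from Lemma~\ref{lem:degree}, uniqueness from the two propositions, and the estimate from~\eqref{eq:tube}.
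\end{proof}

Both propositions use the linearization of $u\cdot\nabla\omega$ at $G$. We have $K*G=\Omega x^\perp$ with $\Omega:=(1-\e^{-r^2/4})/(2\pi r^2)$, and
\begin{equation}\label{eq:Lambda}
\Lambda h:=(K*G)\cdot\nabla h+(K*h)\cdot\nabla G=\Omega\,\partial_\theta(h+V\psi_h),\qquad V:=\frac G{2\Omega}=\frac{r^2/4}{\e^{r^2/4}-1}.
\end{equation}
Let $\mathcal H$ be the space of functions $\psi$ with $\nabla\psi\in L^2$ and mean zero on every circle centered at the origin. Such functions satisfy $\|\psi/r\|_2\leq\|\nabla\psi\|_2$. Set
\[
\mathcal B(\psi):=\int\big(|\nabla\psi|^2-V\psi^2\big).
\]

\begin{lemma}\label{lem:form}
On the angular modes of order at least $2$, $\mathcal B(\psi)\geq\frac15\|\nabla\psi\|_2^2$. For every $\psi\in\mathcal H$, there is $b\in\R^2$ such that $\|\nabla(\psi-b\cdot\nabla\psi_G)\|_2^2\lesssim\mathcal B(\psi)$.
\end{lemma}

\begin{proof}
Since $\e^t-1\geq t+\frac{t^2}2+\frac{t^3}6\geq\frac54t^2$, we have $r^2V\leq\frac{16}5$. On modes of order at least $2$ we have $\|\nabla\psi\|_2^2\geq4\|\psi/r\|_2^2$, which gives the first claim. The components of $\nabla\psi_G=\Omega x$ lie in $\mathcal H$, solve $(\Delta+V)\psi=0$, and have the positive radial profile $r\Omega$. By the ground state substitution, $\mathcal B$ is nonnegative on the modes of order $1$ and vanishes only on the span of these two functions. Finally, $\int V\psi^2$ is a compact form on $\mathcal H$, so $\mathcal B$ is coercive on the orthogonal complement of its kernel.
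\end{proof}

\subsection{Proof of Proposition~\ref{prop:all-tubes}}

Let $\sigma:=(\Gamma\sqrt\delta)^{-1}$, so that $\Gamma^{-1}\leq\sigma\leq\ell^{-A}$. The powers of $\ell$ hidden in $\lessapprox$ will not depend on $A$. Since $\int|x|^2\omega\leq4/\delta\leq\Gamma^3$, Corollary~\ref{cor:gaussian} applies. Let $a$, $\eta$, and $h$ be as given there, and put $y:=x-a$. By~\eqref{eq:eta}, $\eta^2\lesssim\ell\sigma$ is small. By~\eqref{eq:moments},
\begin{equation}\label{eq:centered}
\int y\,h=\int y\,\omega=-a,\qquad\int Q(y)\,\omega=4+Q(a).
\end{equation}
The Cauchy--Schwarz inequality then gives $Q(a)^{1/2}\leq\eta\big((4+Q(a))^{1/2}+2\big)$, so $Q(a)\lesssim\eta^2$.

We first show that the elongation of the core along the axes is quadratically small.

\begin{lemma}\label{lem:elongation}
With $\varphi(y):=\chi_\ell(y)(y_1^2-y_2^2)$, we have $|\int\varphi(y)\,\omega|\lessapprox\eta^2+\Gamma^{-1}$.
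\end{lemma}

\begin{proof}
In this proof the polar coordinates, $\Omega$, $V$, and $\Lambda$ are centered at $a$. By Lemma~\ref{lem:form} and the Lax--Milgram theorem, there is a function $z$ in the mode $\cos2\theta$ with
\[
\Delta z=V(\varphi-z),\qquad\|\nabla z\|_2\lesssim1.
\]
By elliptic regularity, $\Delta z$ is a Schwartz function, uniformly in $\ell$. Its moments of order $0$ and $1$ vanish, so $|\nabla^kz|\lesssim_k(1+r)^{-2-k}$. Consequently $F:=-\partial_\theta(\varphi-z)/(4\Omega)$ is smooth and
\[
\Omega\,\partial_\theta F=\varphi-z,\qquad|\nabla^2F|+(1+r)|\nabla F|\lessapprox1.
\]
By~\eqref{eq:Lambda} and $\int\psi_h\Delta z=\int hz$,
\[
-\int F\Lambda h=\int(\varphi-z)(h+V\psi_h)=\int\varphi h=\int\varphi\,\omega.
\]
On the other hand, $u\cdot\nabla\omega=\Lambda h+(K*h)\cdot\nabla h$, so testing with $F$ gives
\[
\int F\Lambda h=\frac1\Gamma\int(\Delta F-Mx\cdot\nabla F)\,\omega+\int h\,(K*h)\cdot\nabla F.
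\]
The first term is $\lessapprox\Gamma^{-1}$ in absolute value, since $|Ma|\lesssim1$. The second is $\lessapprox\eta^2$ by~\eqref{eq:sym} and~\eqref{eq:h}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:all-tubes}, \eqref{eq:T1}]
The definition of $\eta$ gives $\int_{|y|>\ell}\omega\leq2\eta^2+\Gamma^{-2}$. Because $\omega\preceq G$, every ball centered at $a$ carries no more mass under $\omega$ than under $G_a$. Therefore
\[
\int\chi_\ell(y)|y|^2\omega\geq\int\min(|y|^2,\ell^2)\,G_a-\ell^2\int_{|y|>\ell}\omega\geq4-2\ell^2(\eta^2+\Gamma^{-2}).
\]
Here the constant $4$ is exactly the one in~\eqref{eq:centered}. As $Q(y)=|y|^2+\lambda(y_1^2-y_2^2)$, subtracting and using Lemma~\ref{lem:elongation} gives
\begin{equation}\label{eq:far}
\int\big(1-\chi_\ell(y)\big)Q(y)\,\omega\lessapprox\eta^2+\Gamma^{-1}.
\end{equation}
Now write
\[
\int x_1x_2\,\omega=\int\chi_\ell(y)y_1y_2\,h+\int\big(1-\chi_\ell(y)\big)y_1y_2\,\omega-a_1a_2.
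\]
In absolute value, the first term is $\lessapprox\eta$ and the other two are $\lessapprox\delta^{-1/2}(\eta^2+\Gamma^{-1})$. Inserting this in~\eqref{eq:eta},
\[
\eta^2\lessapprox\Gamma^{-1}\eta+\sigma(\eta^2+\Gamma^{-1}).
\]
For large $A$, it follows that $\eta^2\lessapprox\sigma/\Gamma$. Splitting $-a=\int y\,\omega$ with the same cutoff, and using the Cauchy--Schwarz inequality and~\eqref{eq:far},
\[
|a|\lessapprox\eta+\Big(\frac\sigma\Gamma\Big)^{1/2}\Big(\frac1{\Gamma\delta}\Big)^{1/2}=\eta+\sigma^{3/2}.
\]
For large $A$ we thus have $|a|\leq1$, $\eta^2\leq\Gamma^{-1}$, and, by~\eqref{eq:h}, $\|K*h\|_\infty\leq\Gamma^{-1/2}$. This implies~\eqref{eq:T1}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:all-tubes}, \eqref{eq:T2}]
Lemma~\ref{lem:inner} now applies to $\omega$. It shows that the annulus $\rho\leq r\leq3\rho$ has mass $O(\e^{-\rho^2/80})$, and that the restriction $\omega_{\rm in}$ of $\omega$ to $B_\rho$ has bounded second moment. As $\delta\geq\Gamma^{-2}$, it is enough to prove that
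\[
\tau:=\int_{r>3\rho}\omega\lesssim\Gamma^{-10}.
\]
From the previous step, $\tau\lesssim\Gamma^{-1}$ and $m:=\int\omega_{\rm in}\geq\frac12$. Let $b=O(1)$ be the center of mass of $\omega_{\rm in}$, and from now on let $y:=x-b$. Then
\[
K*\omega_{\rm in}=mK(y)+O(|y|^{-3})\quad\text{for }r>3\rho.
\]

Let $P$ be either $|y|^2$ or $y_1y_2$. We test with $\xi P$, where $\xi$ is the cutoff from the proof of Lemma~\ref{lem:outer}. This function has bounded Hessian, so the kernel in~\eqref{eq:sym} is bounded. Terms involving the annulus are exponentially small in $\Gamma$, and pairs of points in $B_\rho$ contribute nothing. Pairs of points outside $B_{3\rho}$ contribute $O(\Gamma\tau^2)=O(\tau)$. The error in $K*\omega_{\rm in}$ contributes $O(\Gamma\rho^{-2}\tau)=O(\tau)$. What remains is
\[
\int_{r>3\rho}\big(\Gamma mK(y)-Mx\big)\cdot\nabla P\ \omega=O(\tau+\Gamma^{-10}).
\]
For $P=|y|^2$, we have $K(y)\cdot\nabla P=0$ and $Mx\cdot\nabla P\geq\frac12Q(y)-\frac12Q(b)$. Hence
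\[
\int_{r>3\rho}Q(y)\,\omega\lesssim\tau+\Gamma^{-10}.
\]
For $P=y_1y_2$ and $r>3\rho$, we have
\[
\Gamma K(y)\cdot\nabla P=-\frac\Gamma{2\pi}+\frac{\Gamma y_1^2}{\pi|y|^2}=-\frac\Gamma{2\pi}+O\big(Q(y)\big),\qquad|Mx\cdot\nabla P|\lesssim\frac{1+Q(y)}{\sqrt\delta}.
\]
Therefore $\tau\lesssim\sigma(\tau+\Gamma^{-10})$. Since $\sigma$ is small, $\tau\lesssim\Gamma^{-10}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:one-tube}}

Let $\omega=G+h$ and $\tilde\omega=G+\tilde h$ be two tubes, and set
\[
g:=\omega-\tilde\omega,\qquad n:=\|g\|_1+\|\nabla g\|_2.
\]
Then $\int g=0$ and $\int x\,g=0$. With $L$ the operator associated with $\omega$,
\begin{equation}\label{eq:difference}
Lg=\Gamma(K*g)\cdot\nabla\tilde\omega.
\end{equation}
Splitting into low and high frequencies gives
\begin{equation}\label{eq:nash}
\|g\|_2+\|K*g\|_\infty\lesssim\|g\|_1^{1/2}\|\nabla g\|_2^{1/2}\leq n.
\end{equation}
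By Kato's inequality, $-L|g|\leq s:=C\Gamma n|\nabla\tilde\omega|$. Take $\beta=1/20000$. The Cauchy--Schwarz inequality, Lemma~\ref{lem:levels}, and~\eqref{eq:tails} give $\int(1+r^2)E^{25\beta}s\lesssim\Gamma n$. Lemma~\ref{lem:outer} therefore shows that
\begin{equation}\label{eq:g-tail}
\int_{r>\ell}(1+r^2)|g|\lesssim\Gamma\e^{-\beta\ell^2/4}n\leq\Gamma^{-10}n.
\end{equation}
Let $\bar g$ be the angular average of $g$, and let $g_\perp:=g-\bar g$ and $\psi:=\psi_{g_\perp}\in\mathcal H$. The fast rotation makes the nonradial part small.

\begin{lemma}\label{lem:nonradial}
We have
\[
\|\nabla\psi\|_2\lessapprox\Gamma^{-1}n,\qquad\|g_\perp\|_2+\|\nabla\psi\|_\infty\lessapprox\Gamma^{-1/2}n,\qquad\|g_\perp\|_3\lessapprox\Gamma^{-1/3}n.
\]
\end{lemma}

\begin{proof}
Equation~\eqref{eq:difference} can be written as
\begin{equation}\label{eq:flux}
\Gamma\Lambda g=\dv\Phi,\qquad\Phi:=\nabla g+Mx\,g-\Gamma(K*h)g-\Gamma(K*g)\tilde h.
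\end{equation}
By~\eqref{eq:tube} and~\eqref{eq:nash}, $\|\Phi\|_{L^2(B_{2\ell})}\lessapprox n$. Define $F\in\mathcal H$ by $\Omega\,\partial_\theta F=\chi_\ell\psi$. It is supported in $B_{2\ell}$ and $\|\nabla F\|_2\lessapprox\|\nabla\psi\|_2$. Multiplying~\eqref{eq:flux} by $F$ and using~\eqref{eq:Lambda},
\[
\Big|\int\chi_\ell\psi\,(g_\perp+V\psi)\Big|\lessapprox\Gamma^{-1}n\|\nabla\psi\|_2.
\]
We have $|\psi|\lesssim rn$ by~\eqref{eq:nash}. So by~\eqref{eq:g-tail} and the decay of $V$, removing the cutoff costs $O(\Gamma^{-10}n^2)$. Without the cutoff the integral is $-\mathcal B(\psi)$, and thus
\[
\mathcal B(\psi)\lessapprox\Gamma^{-1}n\|\nabla\psi\|_2+\Gamma^{-10}n^2.
\]
Take $b$ from Lemma~\ref{lem:form} and put $\psi_0:=\psi-b\cdot\nabla\psi_G$, so that $g_\perp=b\cdot\nabla G+\Delta\psi_0$. Multiply this by $x\chi_\ell$ and integrate. The left side is $O(\Gamma^{-10}n)$, because $\int x\,g=0$. Hence $|b|\lesssim\ell\|\nabla\psi_0\|_2+\Gamma^{-10}n$, and $\|\nabla\psi\|_2^2\lessapprox\mathcal B(\psi)+\Gamma^{-20}n^2$. This proves the first bound. The others follow from $\|\nabla g_\perp\|_2\leq n$ and the interpolation inequalities
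\[
\|g_\perp\|_2+\|\nabla\psi\|_\infty\lesssim\|\nabla\psi\|_2^{1/2}\|\nabla g_\perp\|_2^{1/2},\qquad\|g_\perp\|_3\lesssim\|g_\perp\|_2^{2/3}\|\nabla g_\perp\|_2^{1/3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:one-tube}]
By~\eqref{eq:Lambda} and~\eqref{eq:flux}, the flux of $\Phi$ through every centered circle vanishes. The same is true of any divergence-free field. Therefore $\bar g'+\frac r2\bar g=J$, where $J$ is the angular average of
\[
\Big(\Gamma(K*h)\cdot\frac xr-\frac{\lambda r}2\cos2\theta\Big)g_\perp+\Gamma\,\tilde h\,\nabla^\perp\psi\cdot\frac xr.
\]
By~\eqref{eq:tube}, $\|\tilde h\|_3\lesssim\|\tilde h\|_2^{2/3}\lessapprox\Gamma^{-2/3}$. Lemma~\ref{lem:nonradial} then gives $\|J\|_{L^3(B_\ell)}\lessapprox\Gamma^{-1/6}n$, and H\"older's inequality gives $\int_0^\ell|J|\dd r\lessapprox\Gamma^{-1/6}n$. Solving the differential equation, for some constant $\kappa$,
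\[
\bar g=\kappa G+G\int_0^r\frac JG,\qquad\Big\|G\int_0^r\frac JG\Big\|_{L^1(B_\ell)}\leq4\pi\int_0^\ell|J|\dd r.
\]
Since $\int_{B_\ell}\bar g=O(\Gamma^{-10}n)$, we also get $|\kappa|\lessapprox\Gamma^{-1/6}n$. Together with~\eqref{eq:g-tail} and Lemma~\ref{lem:nonradial}, this shows that
\begin{equation}\label{eq:g-L1}
\|g\|_1\lessapprox\Gamma^{-1/6}n.
\end{equation}
By~\eqref{eq:nash}, it follows that $\|g\|_2+\|K*g\|_\infty\lessapprox\Gamma^{-1/12}n$.

Finally, multiply~\eqref{eq:difference} by $g$. Using Lemma~\ref{lem:nonradial} and~\eqref{eq:tube},
\[
\|\nabla g\|_2^2=\tfrac12\|g\|_2^2-\Gamma\int g_\perp\nabla^\perp\psi\cdot\nabla G+\Gamma\int\tilde h\,(K*g)\cdot\nabla g\lessapprox\Gamma^{-1/12}n^2.
\]
With~\eqref{eq:g-L1}, this gives $n\lessapprox\Gamma^{-1/24}n$. For large $\Gamma$ we conclude that $n=0$, so $\omega=\tilde\omega$.
\end{proof}

\end{document}
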